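\documentclass[12pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Amenable radicals and the edge of the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated, non-amenable linear group carries a symmetric, finitely supported random walk with return probabilities of order $\rho^n n^{-3/2}$ if and only if its amenable radical is finite. If the radical is trivial, then the group has a Cayley graph with purely absolutely continuous spectrum. Both conclusions extend to acylindrically hyperbolic groups.
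\end{abstract}

\section{Introduction}

The spectral radius of a random walk on a group detects amenability. Much less is understood about finer spectral data, such as the type of the spectrum and the density of states near its edge. We relate these data to the \emph{amenable radical} of the group, that is, to its largest amenable normal subgroup.

Let $\Gamma$ be a finitely generated group. A probability measure $\mu$ on $\Gamma$ is called \emph{admissible} if it is symmetric and its support is a finite generating set containing $e$. We write $\mu^n$ for its convolution powers and $\rho$ for its spectral radius. Kesten \cite{Kes} proved that $\rho=1$ exactly when $\Gamma$ is amenable, and that dividing by an amenable normal subgroup does not change $\rho$. On non-abelian free groups, $\mu^n(e)$ is asymptotic to a multiple of $\rho^n n^{-3/2}$ \cite{Lal}. This was extended to cocompact Fuchsian groups in \cite{GL}, to non-elementary hyperbolic groups in \cite{Gou}, and to spectrally non-degenerate walks on relatively hyperbolic groups in \cite{Dus}.

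Beyond hyperbolic groups, the exponent may depend on the measure, as Cartwright \cite{Car} showed for $\mathbb Z^d*\mathbb Z^d$ with $d\ge5$. Exponents larger than $3/2$ also occur for product measures and on semisimple Lie groups of higher rank \cite{Bou}. The value $3/2$ is the smallest one that can be expected of a transient walk (see \cite{Tan}), and this raises the problem of determining the groups which attain it. Our main result solves this problem for linear groups over arbitrary fields.

\begin{theorem}\label{main}
Let $\Gamma$ be a finitely generated, non-amenable linear group. The following are equivalent:
\begin{enumerate}
\item[(a)] The amenable radical of $\Gamma$ is finite.
\item[(b)] Some admissible $\mu$ satisfies $\limsup_n n^{3/2}\rho^{-n}\mu^n(e)>0$.
\item[(c)] Some admissible $\mu$ satisfies $\mu^n(x)\sim C(x)\rho^n n^{-3/2}$, with $C(x)>0$, for all $x\in\Gamma$.
\end{enumerate}
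All three statements hold for any finitely generated, acylindrically hyperbolic group.
\end{theorem}

The existence part follows from a description of the whole spectrum. Cayley graphs with explicit spectra are discussed in \cite{Har}. The more general results available exclude eigenvalues \cite{BSV,Nac} or give a logarithmic modulus of continuity for the spectral measure \cite{Bor}. Absolute continuity, which serves as a hypothesis for quantum mixing in \cite{BLS}, is harder to obtain. To our knowledge, it was not known whether every torsion-free hyperbolic group has a Cayley graph with this property.

\begin{theorem}\label{ac}
Let $\Gamma\ne\{e\}$ be a finitely generated group with trivial amenable radical, which is linear or acylindrically hyperbolic. Then any finite subset of $\Gamma$ is contained in a finite, symmetric generating set $S\ni e$ with the following properties. The Markov operator of the uniform measure $\mu$ on $S$ has purely absolutely continuous spectrum $[\rho',\rho]$, and its spectral measure is
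\[
k(t)\sqrt{(\rho-t)(t-\rho')}\,dt,
\]
with $k$ positive and real analytic on $[\rho',\rho]$. Moreover, $\mu$ satisfies (c).
\end{theorem}

We assume neither discreteness nor algebraicity of the matrix entries. The theorem applies, for instance, to $\mathrm{SL}_3(\mathbb Z[t])$, to torsion-free hyperbolic groups which are not cyclic, to mapping class groups of closed surfaces of genus at least three, and to $\mathrm{Out}(F_n)$ with $n\ge3$. By Cartwright's examples, the exponent $3/2$ cannot be expected for every admissible measure.

The converse part needs no linearity. Although an infinite amenable normal subgroup is invisible to the spectral radius, it always shows up in the polynomial correction.

\begin{theorem}\label{obstruction}
Let $\mu$ be an admissible measure on a non-amenable group $\Gamma$, which has an infinite amenable normal subgroup $\Lambda$. Then $\mu^n(e)=o(\rho^n n^{-3/2})$. If $\Lambda$ contains a finitely generated subgroup whose balls of radius $r$ have at least $cr^d$ elements, for some $c,d>0$, then
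\[
\mu^n(e)=O(\rho^n n^{-(3+d)/2}).
\]
\end{theorem}

Product measures on $F_2\times\mathbb Z^d$ show that this exponent is optimal.

Section \ref{prelim} collects notation and standard facts, and Section \ref{normal} contains the proof of Theorem \ref{obstruction}. In Section \ref{separated}, we determine the spectrum for generating sets which satisfy three metric conditions. Such sets are constructed for linear groups in Section \ref{linear} and for acylindrically hyperbolic groups in Section \ref{acyl}, where the proofs of Theorems \ref{main} and \ref{ac} are completed. Section \ref{application} derives a gap between the exponents $3/2$ and $2$.

\section{Preliminaries}\label{prelim}

\subsection{Random walks}

For $a\in\Gamma$, let $R_a$ be the unitary operator on $\ell^2(\Gamma)$ given by $R_af(x)=f(xa)$. The \emph{Markov operator} of an admissible measure $\mu$ is $P:=\sum_s\mu(s)R_s$, and $\rho=\|P\|$. We have $P^n\delta_e=\mu^n$. The \emph{spectral measure} of $P$ is the one associated with $\delta_e$. Since $P$ commutes with left translations, its spectrum is the support of this measure, and is purely absolutely continuous if this measure is absolutely continuous.

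The operator $P-\mu(e)$ has non-negative entries, so its norm is the top of its spectrum. Hence
\begin{equation}\label{lazy}
2\mu(e)-\rho\le P\le\rho.
\end{equation}
In particular, $\mu^{2n+1}(e)\le\rho\,\mu^{2n}(e)$, and the sequence $u_n:=\rho^{-2n}\mu^{2n}(e)$ is non-increasing.

\subsection{Renormalization}

Let $h>0$ satisfy $Ph\le\lambda h$, with $\lambda\le2$. Then $\mu(s)h(xs)\le2h(x)$, which gives the Harnack inequality
\begin{equation}\label{harnack}
|\log h(xs)-\log h(x)|\le C_1\qquad(x\in\Gamma,\ s\in\supp\mu),
\end{equation}
where $C_1$ depends only on $\mu$. If $\chi$ is finitely supported, or if $\chi$ is bounded and $h\in\ell^2(\Gamma)$, then expanding the square shows that
\begin{equation}\label{ground}
\langle(\lambda-P)(\chi h),\chi h\rangle=\sum_x\chi^2h\,(\lambda-P)h+\frac12\sum_{x,s}\mu(s)h(x)h(xs)\big(\chi(x)-\chi(xs)\big)^2.
\end{equation}

\subsection{Acylindrically hyperbolic groups}\label{ahfacts}

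An isometric action is \emph{acylindrical} if for any $C$ there exist $R$ and $M$, such that for any two points at distance at least $R$, at most $M$ elements move both points by at most $C$. A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic geodesic space. Its amenable radical is then finite \cite[Section 7]{Osi}. A loxodromic element $a$ lies in a unique maximal virtually cyclic subgroup $E(a)$, consisting of all $b$ with $ba^pb^{-1}=a^{p'}$ for some $p,p'\neq0$. Two elements are \emph{commensurable} if some non-zero powers of them are conjugate.

We use two facts from \cite[Section 5]{Hul}. First, the quotient by the amenable radical is acylindrically hyperbolic. Second, if this radical is trivial, then for a suitable such action and any $q$, there are pairwise non-commensurable loxodromic elements $a_1,\dots,a_q$ with $E(a_i)=\langle a_i\rangle$.

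\section{Amenable normal subgroups}\label{normal}

The aim of this section is to prove Theorem \ref{obstruction}. We first need an estimate for the quotient group. It is a case of the conjecture discussed in \cite{Tan}, and we include a proof, based on the level sets of the Green function and a cutoff of Agmon type.

\begin{proposition}\label{upper}
If $\Gamma$ is non-amenable and $\mu$ is admissible, then $u_n=O(n^{-3/2})$.
\end{proposition}

\begin{proof}
All constants in this proof depend only on $\mu$. For $0<\varepsilon\le1$, let $\lambda:=\rho+\varepsilon$, $G:=(\lambda-P)^{-1}\delta_e$ and $F:=G/G(e)$. Then $F(x)$ is the generating function of the first visit to $x$, evaluated at $1/\lambda$. Thus $F(x^{-1})=F(x)\le1$ and $F(xy)\ge F(x)F(y)$. Moreover, $(\lambda-P)F=\delta_e/G(e)$. We claim that the sets $B_t:=\{F\ge e^{-t}\}$ satisfy
\begin{equation}\label{level}
\sum_{x\in B_t}F(x)^2\le Ct/G(e)\qquad(t\ge1).
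\end{equation}

Fix $y\in\Gamma$ and put $h(x):=F(yx)/F(y)$. Then $h(e)=1$, $(\lambda-P)h\ge0$ and $F\le h\le1/F$. Let $\theta:=\log(h/F)$, $\tau:=2t+2C_1$ and $\psi:=\max\{\tau-\theta,0\}$. Summing $\psi\,(h(\lambda-P)F-F(\lambda-P)h)$ over $\Gamma$ and symmetrizing gives
\[
\frac12\sum_{x,s}\mu(s)\big(F(x)h(xs)-h(x)F(xs)\big)\big(\psi(x)-\psi(xs)\big)\le\frac{\tau}{G(e)}.
\]
The sums converge absolutely, since $F,h\in\ell^2(\Gamma)$. Both factors have the sign of $\theta(xs)-\theta(x)$, or vanish, so all terms are non-negative.

Write $c_s(x):=F(xs)/F(x)$. For $x\in B_t$, both $\theta(x)$ and $\theta(xs)$ are at most $\tau$. Therefore, the product of the two factors is
\[
F(x)h(x)\big(c_s(yx)-c_s(x)\big)\big(\log c_s(yx)-\log c_s(x)\big)\ge cF(x)h(x)\big(c_s(yx)-c_s(x)\big)^2,
\]
by (\ref{harnack}). Multiply by $F(y)^2$ and sum over $y$. Since $F(y)^2h(x)\ge F(x)F(yx)^2$, we obtain
\[
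\sum_{x\in B_t}F(x)^2\sum_s\mu(s)\|R_sF-c_s(x)F\|^2\le\frac{Ct}{G(e)}\|F\|^2.
\]
As $\|R_sF\|=\|F\|$, we have $\|R_sF-F\|\le2\|R_sF-cF\|$ for any $c\ge0$. Also, $\sum_s\mu(s)\|R_sF-F\|^2\ge2(1-\rho)\|F\|^2$, and $\rho<1$. This proves (\ref{level}). Since $e\in B_1$, it also shows that $G(e)\le C$.

Now let $L:=\varepsilon^{-1/2}$ and $\chi:=\min\{1,-L^{-1}\log F\}$. Since $\chi(e)=0$, formulas (\ref{harnack}), (\ref{ground}) and (\ref{level}) give
\[
\varepsilon\|\chi F\|^2\le CL^{-2}\sum_{x\in B_{L+C_1}}F(x)^2\le\frac{C}{L\,G(e)}.
\]
Outside $B_L$ we have $\chi=1$. Hence $\|F\|^2\le C\varepsilon^{-1/2}/G(e)$, and $\|G\|^2\le C\varepsilon^{-1/2}$. For $\varepsilon=1/n$, on the other hand,
\[
\|G\|^2=\sum_{m\ge0}(m+1)\lambda^{-m-2}\mu^m(e)\ge c\sum_{m\le n}m\,u_m\ge c'n^2u_n.\qedhere
\]
\end{proof}

The next proof renormalizes by a function lifted from the quotient, and then estimates the energy over a finite part of the quotient and its translates. This is a discrete form of a technique used for Riemannian coverings by Brooks \cite{Bro} and Polymerakis \cite{Pol}.

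\begin{proof}[Proof of Theorem \ref{obstruction}]
The group $\Gamma/\Lambda$ is non-amenable, and the image of $\mu$ on it has spectral radius $\rho$. From Proposition \ref{upper},
\begin{equation}\label{fiber}
\rho^{-2n}\sum_{a\in\Lambda}\mu^{2n}(a)\le C_2n^{-3/2}.
\end{equation}
By (\ref{harnack}), the functions $F$ of the preceding proof, formed on $\Gamma/\Lambda$, have a positive subsequential limit as $\varepsilon\to0$. Its lift $h$ to $\Gamma$ satisfies $Ph\le\rho h$, and $h(xa)=h(x)$ for $a\in\Lambda$.

Let $f=\chi h$ be finitely supported and $a\in\Lambda$. Then $f(xa)-f(x)=h(x)(\chi(xa)-\chi(x))$. Write $a$ as a word in $\supp\mu$ and telescope along this word. The Cauchy--Schwarz inequality, (\ref{harnack}) and (\ref{ground}) yield
\[
\|R_af-f\|^2\le C_a\langle(\rho-P)f,f\rangle.
\]
By the triangle inequality, we may take $C_a\le Cr^2$ on the ball of radius $r$ of a fixed finitely generated subgroup of $\Lambda$.

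For $f=\mu^n$, the left side equals $2(\mu^{2n}(e)-\mu^{2n}(a))$. By (\ref{lazy}), we have $2\mu(e)(\rho-P)\le\rho^2-P^2$. Averaging over a finite set $B\subset\Lambda$ and using (\ref{fiber}), we derive that
\begin{equation}\label{nash}
u_n\le\frac{C_2}{\#B}\,n^{-3/2}+C_B(u_n-u_{n+1}).
\end{equation}
Here $C_B\ge1$ is independent of $n$, and we may take $C_B=C_3r^2$ for the balls above.

The quantity $U:=\limsup n^{3/2}u_n$ is finite by (\ref{fiber}). Solving (\ref{nash}) for $u_{n+1}$ gives $U\le(1-C_B^{-1})U+C_B^{-1}C_2/\#B$, that is, $U\le C_2/\#B$. Since $\Lambda$ is infinite, $U=0$.

For the second claim, let $\alpha:=(3+d)/2$, and let $B$ be the ball of radius $\lfloor\sqrt{n/(2\alpha C_3)}\rfloor$. For large $n$, (\ref{nash}) gives
\[
u_{n+1}\le(1-2\alpha/n)u_n+Cn^{-\alpha-1}.
\]
As $(1-\alpha/n)n^{-\alpha}\le(n+1)^{-\alpha}$, induction shows that $u_n=O(n^{-\alpha})$. Odd times are covered by (\ref{lazy}).
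\end{proof}

\section{Separated generating sets}\label{separated}

Throughout this section, $S_0\ni e$ is a finite, symmetric generating set of $\Gamma$. A \emph{length function} is a subadditive function $N\colon\Gamma\to[0,\infty)$ with $N(e)=0$ and $N(g^{-1})=N(g)$. It need not be proper.

\begin{definition}
Let $D\ge1$. A finite, symmetric set $T\subset\Gamma$ is \emph{$D$-separated over $S_0$} if there are a length function $N$, numbers $\ell>0$ and $0\le K\le\ell/100$, and a relation ``$s$ is \emph{free after} $a$'' between $s\in T$ and $a\in\Gamma$, such that $N\le\ell$ on $S_0\cup T$ and the following hold.
\begin{enumerate}
\item[(S1)] For any $a$, at most $D$ elements of $T$ are not free after $a$.
\item[(S2)] If $s$ is free after $a$, then $N(as)\ge N(a)+\ell-K$. If, in addition, $s^{-1}$ is free after $b^{-1}$, then $N(asb)\ge N(a)+\ell+N(b)-K$.
\item[(S3)] Call $(s,t)$ \emph{$b$-linked} if $N(b)\le K$ and $b=(as)^{-1}a't$ for some $a,a'$, with $s$ free after $a$ and $t$ free after $a'$. Then $e$-linked pairs satisfy $s=t$, and for $b\ne e$ there are at most $D$ pairs which are $b$-linked.
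\end{enumerate}
\end{definition}

\begin{theorem}\label{criterion}
Given $D$ and $S_0$, there exists $q_0$ such that if $T$ is $D$-separated over $S_0$ and $\#T\ge q_0$, then $S:=S_0\cup T$ has the properties stated in Theorem \ref{ac}.
\end{theorem}

The proof compares the spectral measure with the semicircle law. We remove backtracking by the inclusion--exclusion used for planar diagrams \cite{BIPZ}, and show that the remainder is exponentially small. The final analytic step follows the superconvergence argument of Bercovici and Voiculescu \cite{BV}.

Let $Q:=\#S$ and $A:=\sum_{s\in S}R_s$. Elements of $S\smallsetminus T$ are declared never to be free. After replacing $D$ by $D+\#S_0$, condition (S1) holds for $S$. In this section, $C$ denotes constants depending only on $D$.

\begin{lemma}\label{norm}
We have $\|A\|\le2\sqrt{DQ}$. In particular, for any $c_0,\dots,c_m\in\Gamma$, the equation $c_0y_1c_1\cdots y_mc_m=e$ has at most $(2\sqrt{DQ})^m$ solutions in $S^m$.
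\end{lemma}

\begin{proof}
By (S2), it cannot happen that $s$ is free after $x$ and $s^{-1}$ is free after $xs$. Hence
\[
|\langle Af,f\rangle|\le2\sum_x\ \sum_{s\text{ not free after }x}|f(x)||f(xs)|\le2\sqrt{DQ}\,\|f\|^2.
\]
The number of solutions is $\langle R_{c_0}AR_{c_1}\cdots AR_{c_m}\delta_e,\delta_e\rangle$.
\end{proof}

Consider a word $s_1\dots s_n$ in $S$. A pair of positions $i<j$ is \emph{retraced} if $s_j=s_i^{-1}$ and $s_{i+1}\cdots s_{j-1}=e$. Two distinct pairs \emph{conflict} if they share a position or interlace. A \emph{matching} is a set of pairs without conflicts. It is determined by its opening and closing positions, so there are at most $3^n$ matchings. A word is \emph{tame} if any matching which consists of retraced pairs has at most $0.4n$ pairs. For $x\in\Gamma$, put $n_x:=\lceil N(x)/\ell\rceil$.

\begin{lemma}\label{tame}
There are at most $C^nQ^{0.49n+n_x}$ tame words of length $n\ge1$ with product $x$.
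\end{lemma}

\begin{proof}
Let $x_i:=s_1\cdots s_i$ and $h_i:=N(x_i)$. Step $i$ is \emph{ascending} if $s_i$ is free after $x_{i-1}$, and \emph{descending} if $s_i^{-1}$ is free after $x_i$. No step is both.

Reading from the left, a step which is not ascending leaves at most $D$ choices. So at most $(2D)^nQ^{0.49n}$ words have at most $0.49n$ ascending steps. Reading from the right, starting at $x_n=x$, gives the same bound for descending steps. We may therefore assume that all but $0.02n$ steps are ascending or descending.

For $u_0\in(0,\ell]$, call the points of $u_0+\ell\mathbb Z$ \emph{levels}. Step $i$ crosses the level $u$ upwards if $h_{i-1}<u\le h_i$, and downwards if $h_i<u\le h_{i-1}$. A step crosses at most one level. Pair each downward crossing with the last preceding upward crossing of the same level. This gives a matching, which leaves at most $n_x$ crossings unpaired.

An ascending or descending step is \emph{good} if it crosses a level lying at least $K$ below its higher endpoint. By (S2), for a uniformly random $u_0$ this has probability at least $1-2K/\ell\ge0.98$. So we can choose $u_0$ such that at most $0.04n$ steps are not good. Call a pair of the matching good if both of its steps are good. Then at most $0.08n+n_x$ positions lie outside good pairs.

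Let $(i,j)$ be a good pair at level $u$, and let $b:=s_{i+1}\cdots s_{j-1}$. We claim that if this pair is not retraced, then $(s_i,s_j)$ belongs to a set of at most $3D^2$ elements, depending only on $b$. From (S2), for any $c\in\Gamma$,
\begin{align}
s_i^{-1}\text{ free after }c^{-1}&\ \Longrightarrow\ N(x_ic)\ge h_i+N(c)-K,\label{left}\\
s_j\text{ free after }c&\ \Longrightarrow\ N(x_{j-1}c^{-1})\ge h_{j-1}+N(c)-K.\label{right}
\end{align}
Since $h_j<u\le h_i-K$, implication (\ref{left}) shows that $s_i^{-1}$ is not free after $(bs_j)^{-1}$. In the same way, $s_j$ is not free after $s_ib$. Thus, given $b$, each of the two letters leaves at most $D$ choices for the other. This accounts for at most $2D^2$ possibilities in which $s_i^{-1}$ is not free after $b^{-1}$, or $s_j$ is not free after $b$.

In the remaining case, adding (\ref{left}) and (\ref{right}) for $c=b$ gives $N(b)\le K$. Hence $(s_i,s_j^{-1})$ is $b$-linked, with $a=x_{i-1}$ and $a'=x_j$. If $b=e$, then the pair is retraced. Otherwise, (S3) leaves at most $D$ possibilities. This proves the claim.

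Now record the good pairs, and which of them are retraced. There are at most $5^n$ such records. Choose the letters outside good pairs, and one letter for each retraced good pair. Since the word is tame, this can be done in at most $Q^{0.48n+n_x}$ ways. Finally, fill in the other good pairs, innermost first, with at most $3D^2$ choices for each.
\end{proof}

Define the \emph{weight} of a word as $\sum_\sigma(-1)^{\#\sigma}$, where $\sigma$ runs over all matchings consisting of retraced pairs, including the empty one. Let $w_n(x)$ be the total weight of the words of length $n$ with product $x$.

\begin{proposition}\label{weight}
For $n\ge1$, we have $|w_n(x)|\le C^nQ^{0.49n+n_x}$.
\end{proposition}

\begin{proof}
Weights are bounded by $3^n$, so tame words are covered by Lemma \ref{tame}. For any other word, fix a matching $\mathcal M$ consisting of $r>0.4n$ retraced pairs. Given $\sigma$, consider the first pair of $\mathcal M$ which conflicts with no pair of $\sigma\smallsetminus\mathcal M$. If there is one, remove it from $\sigma$ or add it to $\sigma$. This is a sign-reversing involution. It leaves only those $\sigma$ such that every pair of $\mathcal M$ conflicts with a pair of $\sigma$.

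Fix matchings $\mathcal M$ and $\sigma$ with this property. There are at most $9^n$ choices. It suffices to count the words in which all pairs of $\mathcal M\cup\sigma$ are retraced. For $(i',j')\in\sigma$, the subwords on the intervals $[i',j']$ and $[i'+1,j'-1]$ have trivial product. If $(i,j)\in\mathcal M$ conflicts with $(i',j')$, then one of these two intervals contains exactly one of $i$ and $j$.

Choose the $n-2r$ letters outside $\mathcal M$ arbitrarily. Each pair of $\mathcal M$ then carries one unknown letter. Go through the above intervals one at a time. In the current interval, delete the subwords on $[i,j]$ for all pairs $(i,j)\in\mathcal M$ contained in it, which does not change the product. As $\mathcal M$ has no conflicts, the unknowns which remain are precisely those of the pairs with one position in the interval, and each appears once. If $m$ of them have not been chosen yet, then Lemma \ref{norm} leaves at most $(2\sqrt{DQ})^m$ choices for them. Every unknown is chosen at some stage. Hence the number of words is at most
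\[
Q^{n-2r}(2\sqrt{DQ})^r\le C^nQ^{0.4n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $W_x(z):=\sum_{n\ge0}w_n(x)z^n$. Given a word and a matching of retraced pairs, delete the blocks enclosed by the outermost pairs, together with those pairs. This leaves a word with the same product, of length $m$, say. Each of its $m+1$ gaps held a sequence of blocks, and the generating function of one block is $-Qz^2W_e(z)$. Therefore,
\[
W_x(z)=\sum_{m\ge0}(A^m\delta_e)(x)\,\frac{z^m}{(1+Qz^2W_e(z))^{m+1}}.
\]
Put $H:=A/\sqrt Q$, $g_x(\zeta):=((\zeta-H)^{-1}\delta_e)(x)$ and $U_x(z):=zW_x(z/\sqrt Q)$. For small $z\neq0$, the identity reads
\begin{equation}\label{subordination}
g_x\big(1/z+U_e(z)\big)=U_x(z).
\end{equation}
By Proposition \ref{weight}, for large $Q$ every $U_x$ is holomorphic in $|z|<5$. Moreover, $U_e(z)=z+V(z)$, where $V$ has real coefficients and tends to zero uniformly on $|z|\le4$ as $Q\to\infty$. From now on, $Q$ is large.

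The equation $1/z+U_e(z)=\zeta$ is equivalent to
\[
z^2-\zeta z+1+zV(z)=0.
\]
By Rouch\'e's theorem, for $|\zeta|<3$ it has exactly two roots $z_1,z_2$ in $|z|<4$. The functions $z_1+z_2$ and $z_1z_2$ are holomorphic in $\zeta$, real on the real axis, and uniformly close to $\zeta$ and $1$, respectively. Thus, on $|\zeta|<5/2$,
\[
\Delta(\zeta):=(z_1-z_2)^2=(\zeta-\alpha)(\zeta-\beta)\Delta_1(\zeta),
\]
where $\alpha,\beta$ are real and close to $-2,2$, and $\Delta_1$ is holomorphic and close to $1$.

For $|\zeta|>9/4$, Rouch\'e's theorem gives exactly one root $z(\zeta)$ in the unit disc, which is holomorphic and tends to zero at infinity. On the annulus $9/4<|\zeta|<5/2$, it equals $(z_1+z_2+\sqrt\Delta)/2$ for one branch of the square root. Hence $z(\zeta)$ extends holomorphically to $\mathbb C\smallsetminus[\alpha,\beta]$, with values in $|z|<4$. By (\ref{subordination}), we have $g_x(\zeta)=U_x(z(\zeta))$ off the real axis. Near $[\alpha,\beta]$, this means that
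\[
g_x=\frac{U_x(z_1)+U_x(z_2)}2+\frac{\sqrt\Delta}2\cdot\frac{U_x(z_1)-U_x(z_2)}{z_1-z_2}.
\]
The first term and the difference quotient are symmetric in the roots, and so are holomorphic in $\zeta$.

By Stieltjes inversion, the spectral measure of $H$ associated with $\delta_e,\delta_x$ is $k_x(t)\sqrt{(\beta-t)(t-\alpha)}\,dt$ on $[\alpha,\beta]$, with $k_x$ real analytic on this closed interval. For $x=e$, we have $U_e(z_i)=\zeta-1/z_i$, so the difference quotient is $1/(z_1z_2)$. Thus $k_e$ has no zeros, and is positive. Since $P=H/\sqrt Q$, this proves the assertions on the spectrum, with $\rho=\beta/\sqrt Q$.

From (\ref{lazy}), we have $|\alpha|<\beta$. Laplace's method now gives
\[
\mu^n(x)=(c\,k_x(\beta)+o(1))\,\rho^nn^{-3/2},
\]
with $c>0$. Finally, $\mu^{n+m}(x)\ge\mu^m(x)\mu^n(e)$, and $\mu^m(x)>0$ for some $m$. Hence $k_x(\beta)>0$.
\end{proof}

\section{Linear groups}\label{linear}

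In this section, $\Gamma\ne\{e\}$ is a finitely generated linear group with trivial amenable radical. We establish the following.

\begin{proposition}\label{linearsep}
There exists $D$ such that, for any $S_0$, the group $\Gamma$ contains arbitrarily large sets which are $D$-separated over $S_0$.
\end{proposition}

We may assume that the field $\Bbbk$ is countable and algebraically closed. Let $\Bbbk_0$ be its prime field. Let $\mathbf G$ be the identity component of the Zariski closure of $\Gamma$, and $\Gamma_0:=\Gamma\cap\mathbf G$. The adjoint semisimple quotient of $\mathbf G$ is a product of simple groups $\mathbf G_i$. The kernel of $\Gamma_0\to\prod\mathbf G_i$ is solvable and normal in $\Gamma$, and so it is trivial. Since $\Gamma$ is infinite, there is at least one factor.

Fix a non-trivial, irreducible rational representation $W_i$ of each $\mathbf G_i$. Any non-trivial rational representation of $\mathbf G_i$ is injective, has determinant one, and is a finite morphism. In particular, for a given absolute value on $\Bbbk$, a subset of $\mathbf G_i$ is bounded in one such representation if and only if it is bounded in all of them.

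The next lemma replaces discreteness. A similar choice of absolute values appears in \cite{GHW}.

\begin{lemma}\label{values}
For each $i$ there is a finite, non-empty set $\mathcal V_i$ of absolute values on $\Bbbk$, such that:
\begin{enumerate}
\item[(i)] For any $v\in\mathcal V_i$, some element of $\Gamma_0$ has an eigenvalue $\lambda$ on $W_i$ with $|\lambda|_v>1$.
\item[(ii)] If $B\subset\Gamma_0$ is bounded on $W_i$ for all $v\in\mathcal V_i$, and $f$ is a polynomial in the matrix entries on $W_i$, then $|f|_v$ takes finitely many values on $B$, for each $v\in\mathcal V_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The entries of $\Gamma_0$ on $W_i$ lie in a finitely generated ring $\mathcal A$. By Burnside's theorem, some $g_1,\dots,g_m\in\Gamma_0$ form a basis of $\End(W_i)$. So the entries of $g$ are fixed linear combinations of the traces $\tr(gg_l)$. Hence $\Gamma_0$ is bounded for any absolute value which violates (i). It therefore suffices to find a finite set which satisfies (ii) and has a member for which $\Gamma_0$ is unbounded, and then to discard the members violating (i).

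Suppose that some trace is transcendental over $\Bbbk_0$. Embed the normalization of $\operatorname{Spec}\Bbbk_0[\mathcal A]$ as an open subset of a normal projective variety. Take the absolute values of the prime divisors in the complement, extended to $\Bbbk$. They are trivial on $\Bbbk_0$. Elements of $\Bbbk_0[\mathcal A]$ with poles of bounded order along these divisors form a finite dimensional $\Bbbk_0$-space. In particular, a transcendental trace has a pole, and the corresponding absolute value satisfies (i). Moreover, $f(B)$ lies in a finite dimensional $\Bbbk_0$-subspace of $\Bbbk$. Non-zero elements with distinct absolute values are linearly independent over $\Bbbk_0$, which proves (ii).

Otherwise, the traces lie in the algebraic closure $L$ of $\Bbbk_0$ in the fraction field of $\mathcal A$, which is a finite extension of $\Bbbk_0$. The image of $\Gamma_0$ is Zariski dense in $\mathbf G_i$, hence infinite, so $L$ is a number field. Applying an $L$-algebra homomorphism $L[\mathcal A]\to\overline{\mathbb Q}$, we see that the traces are integral outside a finite set of places of $L$. Take these places and the archimedean ones, extended to $\Bbbk$. A set which is bounded for all of them has finite image on $W_i$. This gives (ii), and shows that $\Gamma_0$ is unbounded for one of them.
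\end{proof}

An operator is \emph{proximal} if it has a single eigenvalue of maximal absolute value, counted with algebraic multiplicity. Let $v\in\mathcal V_i$. An element as in (i) is proximal on a suitable exterior power of $W_i$, and hence on a non-trivial composition factor $V$ of it. Its inverse is proximal on $V^*$. Fix dual bases of $V$ and $V^*$, and use the Euclidean norm if $v$ is archimedean and the maximum norm otherwise. Operator norms are then invariant under transposition.

We induce these representations to $\Gamma$. Fix representatives $\sigma$ of $\Gamma/\Gamma_0$, including $e$. For each of the normed spaces $V$ and $V^*$ above and each $\sigma$, take a copy of that space. Denote the resulting finite family by $(V_j)_{j\in J}$, and the dual of $V_j$ by $V_{j^*}$. If $g\sigma=\sigma'g_\sigma$ with $g_\sigma\in\Gamma_0$, then $g$ maps the copy of index $\sigma$ to the copy of index $\sigma'$ by the matrix of $g_\sigma$. In this way we obtain maps $g\colon V_j\to V_{gj}$ of determinant one. Each $V_j$ is an irreducible rational representation of $\mathbf G$, on which some element of $\Gamma_0$ is proximal. The function
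\[
N(g):=\sum_{j\in J}\log\|g|_{V_j}\|
\]
has non-negative terms, is subadditive, and is symmetric by duality. From Lemma \ref{values}, we obtain that
\begin{equation}\label{finite}
\{|f(b|_{V_j})|:N(b)\le K\}\text{ is finite, for any }K,\ j\text{ and linear form }f.
\end{equation}

Let $\mathcal F$ be the space of functions on $\Gamma_0$ spanned by the matrix entries on the spaces $V_j$ and by their pairwise products. Put $D_1:=\dim\mathcal F$. A finite family $(h_\iota)$ in $\Gamma_0$ is \emph{generic} if:
\begin{itemize}
\item a non-zero element of $\mathcal F$ vanishes at fewer than $D_1$ members;
\item a non-zero element of $\mathcal F\otimes\mathcal F$ does not vanish at $D_1^2$ pairs $(h_\iota,h_\kappa)$ whose indices are all distinct.
\end{itemize}
These conditions require finitely many determinants not to vanish, and none of these vanishes identically. Since $\mathbf G$ is connected, the generic families of any given size form a non-empty Zariski open set. By Burnside's theorem, any $D_1$ members of a generic family span each $\End(V_j)$.

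The proof of the next lemma follows Abels, Margulis and Soifer \cite{AMS}.

\begin{lemma}
There exists $\gamma\in\Gamma_0$ such that $\gamma$ and $\gamma^{-1}$ are proximal on every $V_j$.
\end{lemma}

\begin{proof}
Fix a generic family with more than $D_1\#J$ members. By the spanning property, there is $c>0$ such that, for any linear forms $f_j$ on $\End(V_j)$, some member $h$ satisfies $|f_j(h)|\ge c\|f_j\|$ for all $j$.

Let $\delta_j(g):=\|\wedge^2g\|/\|g\|^2\le1$, with norms taken on $V_j$. Given $g,g'\in\Gamma_0$, let $f_j(h)$ be the entry of $ghg'$ corresponding to the largest row of $g$ and the largest column of $g'$. We find a member $h$ with $\|ghg'\|\ge c'\|g\|\|g'\|$ on all $V_j$. Hence $\delta_j(ghg')\le C\delta_j(g)\delta_j(g')$ for all $j$. Combining in this way high powers of proximal elements, one for each $j$, we obtain $g\in\Gamma_0$ with all $\delta_j(g)$ as small as we wish.

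Now choose $h$ with $|\tr(gh)|\ge c'\|g\|$ on all $V_j$. The two largest eigenvalues of $\gamma:=gh$ on $V_j$ satisfy $|\lambda_1|\ge c''\|g\|$ and $|\lambda_1\lambda_2|\le C\delta_j(g)\|g\|^2$. Thus $\gamma$ is proximal on every $V_j$, and so is $\gamma^{-1}$, by duality.
\end{proof}

The group $\Gamma$ acts on $\prod_j\mathbb P(V_j)$. Let $\xi^\pm$ be the point given by the top eigenlines of $\gamma^{\pm1}$.

\begin{lemma}\label{faithful}
Only the identity fixes $\Gamma_0\xi^+$ pointwise, and the same holds for $\Gamma_0\xi^-$.
\end{lemma}

\begin{proof}
Let $Z$ be the pointwise stabilizer. The projection of the orbit to $\mathbb P(V_j)$ is Zariski irreducible and spans $V_j$. For an element of $Z\cap\Gamma_0$, it is covered by finitely many eigenspaces, and hence lies in one of them. So this element is scalar on every $V_j$, and is trivial in every $\mathbf G_i$. Thus $Z\cap\Gamma_0=\{e\}$. Since $Z$ and $\Gamma_0$ normalize each other, they commute. The centralizer of $\Gamma_0$ is a virtually abelian normal subgroup of $\Gamma$, and therefore it is trivial.
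\end{proof}

\begin{proof}[Proof of Proposition \ref{linearsep}]
Let $I:=\{1,\dots,q\}\times\{+,-\}$, and let $\iota\mapsto\bar\iota$ change the sign. Choose a generic family $(h_\iota)_{\iota\in I}$ such that the points $\xi_\iota:=h_\iota\xi^\pm$, with $\pm$ the sign of $\iota$, are distinct. This is a further non-empty open condition. For large $m$, the elements
\[
t_\iota:=h_\iota\gamma^{\pm m}h_{\bar\iota}^{-1}
\]
are distinct and form a symmetric set $T$, with $t_\iota^{-1}=t_{\bar\iota}$. Below, implicit constants may depend on the family but not on $m$, and $o(1)$ refers to $m\to\infty$.

On $V_j$, we have
\begin{equation}\label{rankone}
t_\iota=\lambda_{\iota,j}^m\big(p_{\iota,j}\otimes\varphi_{\iota,j}+o(1)\big),
\end{equation}
where $\lambda_{\iota,j}$ is the top eigenvalue of $\gamma^{\pm1}$, the vector $p_{\iota,j}$ spans the $j$-th component of $\xi_\iota$, and $\varphi_{\iota,j}$ is a non-zero multiple of $p_{\bar\iota,j^*}$. These do not depend on $m$. By duality, $N(t_\iota)=m\ell_0+O(1)$, with the same $\ell_0>0$ for all $\iota$. Put $\ell:=\max_\iota N(t_\iota)$.

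Say that $t_\iota$ is free after $a$ if $\|ap_{\iota,j}\|\ge\eta\|a|_{V_j}\|$ for all $j$. Any $D_1$ of the vectors $p_{\iota,j}$ with indices of the same sign span $V_j$. So for small $\eta>0$, independent of $a$ and $m$, at most $2D_1\#J$ letters are not free after $a$. This is (S1).

If $t_{\bar\iota}$ is free after $b^{-1}$, then transposition shows that $\|\varphi_{\iota,j}\circ b\|\ge c\|b\|$, where $b$ is viewed as a map into $V_j$. Since $\|ap\otimes(\varphi\circ b)\|=\|ap\|\|\varphi\circ b\|$, formula (\ref{rankone}) gives (S2) for all large $m$, with a constant $K$ independent of $m$. We also have $K\le\ell/100$, and $N\le\ell$ on $S_0$, for large $m$.

Let $(t_\iota,t_\kappa)$ be $b$-linked. Then $Y=bY'$, where $Y:=(at_\iota)^{-1}$, $Y':=(a't_\kappa)^{-1}$, and the two letters are free after $a$ and $a'$, respectively. Fix $j$, and view $Y'$ as a map into $V_j$ and $Y$ as a map into $V_{bj}$. From (\ref{rankone}) and freeness, for any vector $w$,
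\[
\|p_{\bar\iota,bj}\wedge Yw\|\le o(1)\|Y\|\|w\|,\qquad\|p_{\bar\kappa,j}\wedge Y'w\|\le o(1)\|Y'\|\|w\|,
\]
uniformly in $a$ and $a'$. Choose $w\neq0$ with $\|Y'w\|\ge\|Y'\|\|w\|/2$. Since $\|b|_{V_j}\|\le e^K$, it follows that $\|p_{\bar\iota,bj}\wedge bp_{\bar\kappa,j}\|=o(1)$, uniformly in $b$. By (\ref{finite}), this wedge product vanishes once $m$ is large. Hence
\begin{equation}\label{incidence}
b\,\xi_{\bar\kappa}=\xi_{\bar\iota}.
\end{equation}
For $b=e$, this forces $\iota=\kappa$.

Let $b\ne e$. For a fixed sign, the condition $bh\xi^\pm=h\xi^\pm$ is the vanishing at $h$ of certain elements of $\mathcal F$, not all of which are zero, by Lemma \ref{faithful}. So (\ref{incidence}) has at most $2D_1$ solutions with $\iota=\kappa$.

For fixed signs, the condition $bh\xi^\pm=h'\xi^\pm$ is the vanishing at $(h,h')$ of certain elements of $\mathcal F\otimes\mathcal F$, not all of which are zero. In (\ref{incidence}), each index determines the other. Therefore, among $3D_1^2$ solutions with $\iota\ne\kappa$, there are $D_1^2$ whose indices are all distinct. By genericity, there are at most $12D_1^2$ solutions with $\iota\ne\kappa$, counting all four choices of signs. This proves (S3), with a constant $D$ independent of $q$ and $S_0$.
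\end{proof}

\section{Acylindrically hyperbolic groups}\label{acyl}

\begin{proposition}\label{acylsep}
A finitely generated, acylindrically hyperbolic group with trivial amenable radical contains arbitrarily large sets which are $2$-separated over any given $S_0$.
\end{proposition}

\begin{proof}
Take an action on a $\delta$-hyperbolic space and elements $a_1,\dots,a_q$ as in Subsection \ref{ahfacts}. Fix a point $o$ and put $N(g):=d(o,go)$. For large $\ell$, let $m_i$ be maximal with $N(a_i^{m_i})\le\ell$, and let $T:=\{a_i^{\pm m_i}\}$. Then $N=\ell+O(1)$ on $T$, where implicit constants do not depend on $\ell$.

The $2q$ fixed points at infinity are distinct. So the Gromov products satisfy $(so|to)_o\le K_0$ for distinct $s,t\in T$, with $K_0$ independent of $\ell$. Say that $s$ is free after $a$ if $(a^{-1}o|so)_o\le K_1:=K_0+\delta$. By hyperbolicity, at most one letter is not free after $a$.

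If $s$ is free after $a$, then $N(as)\ge N(a)+N(s)-2K_1$. If also $s^{-1}$ is free after $b^{-1}$, then $(so|sbo)_o\ge N(s)-K_1$. For large $\ell$, hyperbolicity gives $(a^{-1}o|sbo)_o\le K_1+\delta$, and hence
\[
N(asb)\ge N(a)+N(s)+N(b)-4K_1-2\delta.
\]
This proves (S2), with $K$ independent of $\ell$.

Let $(s,t)$ be $b$-linked, and put $y:=(as)^{-1}o=b(a't)^{-1}o$. By freeness, $s^{-1}o$ is within $O(1)$ of $[o,y]$, and $bt^{-1}o$ is within $O(1)$ of $[bo,y]$. Since $d(o,bo)\le K$, we obtain $d(s^{-1}o,bt^{-1}o)=O(1)$. Write $s^{-1}=f^{m_i}$ and $bt^{-1}b^{-1}=g^{m_l}$, where $f=a_i^{\pm1}$ and $g=ba_l^{\pm1}b^{-1}$. The quasi-geodesics $(f^po)_{0\le p\le m_i}$ and $(g^pbo)_{0\le p\le m_l}$ stay within $O(1)$ of the same segment of length $\ell+O(1)$. Their $p$-th points are at distance $p\tau(f)+O(1)$ and $p\tau(g)+O(1)$ from $o$, where $\tau$ is the stable translation length.

For $p\ge1$, choose $p'$ with $p'\tau(g)=p\tau(f)+O(1)$. If $n+p\le m_i/2$, then $f^{-p}g^{p'}$ moves both $o$ and $f^no$ by $O(1)$, uniformly in $n$ and $p$. Fix $n$ as required by acylindricity, and take sufficiently many, widely spaced values of $p$. For large $\ell$, two of the elements $f^{-p}g^{p'}$ coincide, so a positive power of $f$ equals a positive power of $g$. Hence $i=l$ and $b\in E(a_i)=\langle a_i\rangle$, which gives $s=t$. An element $b\ne e$ lies in at most one of the groups $\langle a_i\rangle$. This proves (S3) with $D=2$.
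\end{proof}

\begin{proof}[Proof of Theorem \ref{ac}]
Enlarge the given subset to a finite, symmetric generating set $S_0\ni e$. Then apply Theorem \ref{criterion}, together with Proposition \ref{linearsep} or Proposition \ref{acylsep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (c) implies (b), and (b) implies (a) by Theorem \ref{obstruction}. Suppose that the amenable radical $\Lambda$ is finite, which is automatic in the acylindrically hyperbolic case. The group $\Gamma/\Lambda$ is non-trivial and has trivial amenable radical. It is acylindrically hyperbolic if $\Gamma$ is. If $\Gamma$ is linear, then so is $\Gamma/\Lambda$, since it embeds in the quotient of the Zariski closure by $\Lambda$.

Let $\bar\mu$ be the measure on $\Gamma/\Lambda$ given by Theorem \ref{ac}, and put $\mu(x):=\bar\mu(x\Lambda)/\#\Lambda$. Then $\mu$ is admissible and $\mu^n(x)=\bar\mu^n(x\Lambda)/\#\Lambda$ for $n\ge1$, which gives (c).
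\end{proof}

\section{An application}\label{application}

For linear groups in characteristic zero, the smallest exponent that a group can attain does not lie strictly between $3/2$ and $2$.

\begin{corollary}
Let $\Gamma$ be a finitely generated linear group in characteristic zero, which is not virtually $\mathbb Z^d$ with $d\le2$. If $\Gamma$ is virtually $\mathbb Z^3$ or has finite amenable radical, then some admissible measure satisfies $\mu^n(e)\asymp\rho^nn^{-3/2}$. In all other cases, every admissible measure satisfies $\mu^n(e)=O(\rho^nn^{-2})$.
\end{corollary}

\begin{proof}
Suppose that $\Gamma$ is amenable, so that $\rho=1$. By the theorems of Tits, Milnor--Wolf and Bass--Guivarc'h, either $\Gamma$ is virtually $\mathbb Z^3$ or its growth is at least of degree four. The classical estimates in terms of volume growth \cite[Chapter III]{Woe} give $\mu^n(e)\asymp n^{-3/2}$ in the first case, and $\mu^n(e)=O(n^{-2})$ in the second.

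Suppose that $\Gamma$ is non-amenable. If its amenable radical is finite, then Theorem \ref{main} applies. Otherwise, the radical contains an element of infinite order, since $\Gamma$ is virtually torsion-free by Selberg's lemma. The claim then follows from Theorem \ref{obstruction} with $d=1$.
\end{proof}

\end{document}
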